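\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{known}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Mahler equations with variable coefficients in two bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ and $\ell$ be multiplicatively independent integers. Adamczewski and Bell proved that, in characteristic zero, a power series that is both $k$- and $\ell$-Mahler is rational. We extend this theorem to divide-and-conquer recurrences whose coefficients lie in an arbitrary field of functions of the index that is stable under affine substitutions. A sequence satisfying such a recurrence in both bases satisfies an ordinary linear recurrence over the same field. For instance, a power series satisfies linear differential Mahler equations in both bases if and only if it is D-finite. We deduce that, in characteristic zero, the $k$-Mahler series are linearly disjoint from the field generated by all solutions of algebraic differential Mahler equations in bases independent of $k$.
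\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Around 1930, Mahler found that a functional equation relating $F(x)$ to $F(x^k)$ can be used to prove the transcendence of values of $F$. Linear equations of this kind later became the algebraic framework for sequences defined through base-$k$ digits. Given a field $K$ and an integer $k\ge2$, a series $F(x)=\sum f(n)x^n\in K[[x]]$ is called \emph{$k$-Mahler} if
\begin{equation}\label{eq:mahler}
\sum_{i=0}^d P_i(x)F(x^{k^i})\in K[x]
\end{equation}
for some polynomials $P_0,\dots,P_d$, not all zero.

Two integers $k,\ell\geq 2$ are \emph{multiplicatively independent} if no positive power of one is a power of the other. Cobham \cite{Co} proved that a sequence generated by finite automata in two such bases is eventually periodic. Loxton and van der Poorten predicted an algebraic form of this result, and Adamczewski and Bell \cite{AB} established it.

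\begin{known}[Adamczewski and Bell]
Let $K$ have characteristic zero and let $k$ and $\ell$ be multiplicatively independent. The only elements of $K[[x]]$ that are both $k$- and $\ell$-Mahler are the rational functions.
\end{known}

Their proof goes by reduction to Cobham's theorem, and Sch\"afke and Singer \cite{SS} gave an analytic one. Several stronger results are now known in characteristic zero. Let $F$ be an irrational $k$-Mahler series. Adamczewski, Dreyfus and Hardouin \cite{ADH} showed that $F$ satisfies no algebraic differential equation. Together with Wibmer \cite{ADHW}, they showed that the series $F(x^{\ell^j})$, $j\geq0$, are algebraically independent. Adamczewski and Faverjon proved that irrational Mahler series in pairwise independent bases are algebraically independent \cite{AF1}, and recently that the corresponding algebras are linearly disjoint over $\overline{\Q}(x)$ \cite{AF2}. In another direction, Medvedev, Nguyen and Scanlon \cite{MNS} treated a class of nonlinear equations of order one.

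\medskip

These results on linear equations all concern recurrences with \emph{constant} coefficients. Indeed, let us agree that $f(n)=0$ when $n$ is not an integer. Then \eqref{eq:mahler} says that
\begin{equation}\label{eq:rec}
\sum_{i=0}^d\sum_{j=0}^e h_{i,j}\,f\Bigl(\frac{n-j}{k^i}\Bigr)=0
\qquad\text{for all large integers } n,
\end{equation}
where the $h_{i,j}\in K$ are not all zero. Many divide-and-conquer recurrences have this shape with coefficients that depend on $n$. An example is $f(n)=nf(\lfloor n/2\rfloor)$, which reads $f(n)=nf(n/2)+nf((n-1)/2)$. For a second example, consider
\[
\mathfrak f(x):=\sum_{n\ge0}\frac{x^{2^n-1}}{(2-1)(2^2-1)\cdots(2^n-1)},
\qquad\text{for which}\qquad \mathfrak f'(x)=\mathfrak f(x^2).
\]
Its coefficients satisfy $nf(n)=f((n-1)/2)$. Because of its gaps, $\mathfrak f$ is not D-finite, that is, it satisfies no linear differential equation with polynomial coefficients. It is not a Mahler series in any base either, since its coefficients do not lie in a finitely generated ring (see \cite{AB}).

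Our purpose is to prove the two-base theorem for all recurrences of this type. The only condition on the coefficients is that they lie in a field stable under changes of index. Let $\mathcal G_K$ be the ring of functions $\Q\to K$, where two functions are identified if, for every $N\ge1$, they agree at all sufficiently large points of $\frac1N\Z$.

\begin{defn}
A \emph{coefficient field} over $K$ is a subfield $H$ of $\mathcal G_K$ that contains $K$ and is stable under $h(n)\mapsto h(an+b)$ for all $a\in\Q_{>0}$ and $b\in\Q$. A sequence $f$ with values in $K$ is \emph{$(H,k)$-Mahler} if it satisfies \eqref{eq:rec} with coefficients $h_{i,j}=h_{i,j}(n)$ in $H$, not all zero. It is \emph{$H$-recurrent} if one can take $d=0$, so that $\sum_j h_j(n)f(n-j)=0$ for all large $n$.
\end{defn}

Examples of coefficient fields are $K$ itself, the field $K(n)$ in characteristic zero, the fields generated by exponentials that appear in Section \ref{sec:connection}, and Hardy's field of logarithmico-exponential functions \cite{Ha}. The last one contains $n^\alpha$, $\log n$ and $2^{n^2}$.

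\begin{thm}\label{thm:main}
Let $K$ be a field, let $H$ be a coefficient field over $K$, and let $k$ and $\ell$ be multiplicatively independent. A sequence is both $(H,k)$- and $(H,\ell)$-Mahler if and only if it is $H$-recurrent.
\end{thm}

In terms of functional equations, this gives the following.

\begin{cor}\label{cor:diff}
Let $K$ have characteristic zero and let $\Delta$ be a torsion-free subgroup of $K^*$, possibly trivial. Let $\mathcal D$ be the ring of operators generated by $K[x]$, by $d/dx$, and by the dilations $F(x)\mapsto F(ax)$, $a\in\Delta$. Let $k$ and $\ell$ be multiplicatively independent, and let $F\in K[[x]]$ satisfy
\[
\sum_i \cL_i\bigl(F(x^{k^i})\bigr)\in K[x]
\qquad\text{and}\qquad
\sum_j \cL'_j\bigl(F(x^{\ell^j})\bigr)\in K[x],
\]
where the $\cL_i\in\mathcal D$ are not all zero and the $\cL'_j\in\mathcal D$ are not all zero. Then $\cL F=0$ for some nonzero $\cL\in\mathcal D$. In particular, a power series satisfies linear differential Mahler equations in both bases if and only if it is D-finite.
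\end{cor}

Variable coefficients also give new information about ordinary Mahler series. We say that $G\in K[[x]]$ satisfies an \emph{algebraic differential $\ell$-Mahler equation} if the series $G^{(i)}(x^{\ell^j})$, $i,j\ge0$, are algebraically dependent over $K(x)$. Let $\mathfrak F_k$ be the field generated over $K(x)$ by all series that satisfy such an equation for some $\ell$ multiplicatively independent of $k$. The integer $\ell$ may depend on the series.

\begin{thm}\label{thm:disjoint}
Let $K$ have characteristic zero and let $k\geq 2$. The $K(x)$-algebra generated by the $k$-Mahler series is linearly disjoint from $\mathfrak F_k$ over $K(x)$.

In particular, if $F$ is an irrational $k$-Mahler series and $\ell$ is multiplicatively independent of $k$, then the series $F^{(i)}(x^{\ell^j})$, $i,j\ge0$, are algebraically independent over $\mathfrak F_k$.
\end{thm}

Some remarks are in order.

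\begin{itemize}
\item The theorem of Adamczewski and Bell is the case of Theorem \ref{thm:main} where $H=K$ has characteristic zero. Our proof is algebraic. It uses neither their theorem nor that of Cobham.

\medskip

\item The field $\mathfrak F_k$ contains every differentially algebraic series and every solution of a linear or algebraic Mahler equation in a base independent of $k$. So Theorem \ref{thm:disjoint} contains the results on Mahler power series quoted above from \cite{ADH,ADHW,AF1,AF2}, and its proof does not use them. It goes further by allowing the equations in the other bases to be both nonlinear and differential. Unlike \cite{AF1,AF2}, it says nothing about values.

\medskip

\item The bases must be independent. The characteristic sequence of the powers of $m$ is $(K,m^a)$-Mahler for all $a\ge1$, and its gaps prevent it from being $H$-recurrent for any $H$.

\medskip

\item The requirement that $H$ be a field excludes periodic coefficients, and these do create new solutions. For every prime $p$, the divisor function $\tau$ satisfies
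\[
\mathbf 1_{p\mid n}\,\tau(n)=2\tau(n/p)-\tau(n/p^2).
\]
Yet $\sum\tau(n)x^n$ is irrational, since it is equivalent to $\frac1{1-x}\log\frac1{1-x}$ as $x\to1^-$.

\medskip

\item We do not obtain a common generalization of the two theorems. In particular, we do not know whether a solution of a linear differential Mahler equation can be differentially algebraic without being D-finite.
\end{itemize}

\medskip

In Section \ref{sec:connection} we deduce Corollary \ref{cor:diff} and explain the link with Cobham's theorem. Section \ref{sec:sketch} outlines the proofs. Theorem \ref{thm:main} is proved in Sections \ref{sec:modules}--\ref{sec:proof1}, and Theorem \ref{thm:disjoint} in Sections \ref{sec:hahn}--\ref{sec:proof2}.

\section{Connection with functional equations and Cobham's theorem}\label{sec:connection}

The operators $x$, $x\,d/dx$ and $F(x)\mapsto F(ax)$ send the coefficient sequence $f(n)$ to $f(n-1)$, $nf(n)$ and $a^nf(n)$, respectively. To deduce Corollary \ref{cor:diff}, we thus need a coefficient field containing $n$ and the functions $a^n$. We use the Skolem--Mahler--Lech theorem in the following form (see \cite{EPSW}). In characteristic zero, if no quotient of two of the nonzero numbers $\beta_1,\dots,\beta_r$ is a root of unity, and if the polynomials $p_i$ are not all zero, then $\sum p_i(n)\beta_i^n$ vanishes for only finitely many integers $n\geq0$.

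\begin{proof}[Proof of Corollary \ref{cor:diff}, assuming Theorem \ref{thm:main}]
Only finitely many dilations occur, so we may assume that $\Delta$ is free with basis $a_1,\dots,a_s$. Extend each map $n\mapsto a_i^n$ to a homomorphism $\Q\to\overline K^{*}$. For $c\in\Q^s$, put $e_c(n):=\prod_i a_i^{c_in}$. If $c\ne c'$ and $N\ge1$, then $e_c(1/N)/e_{c'}(1/N)$ is not a root of unity. Hence every finite sum $\sum_c p_c(n)e_c(n)$, with $p_c\in\overline K[n]$ not all zero, is invertible in $\mathcal G_{\overline K}$. These sums generate a coefficient field $H$ over $\overline K$.

After multiplication by a power of $x$, the two equations show that $f$ is $(H,k)$- and $(H,\ell)$-Mahler. So $f$ is $H$-recurrent. The recurrence has its coefficients in $H_m:=\overline K(n,a_1^{n/m},\dots,a_s^{n/m})$ for some $m$. This field is stable under $n\mapsto n\pm1$ and is finite over $H_1$. Therefore the shifts of $f$, considered for large $n$, span a finite-dimensional space over $H_m$, and hence over $H_1$. Clearing denominators in a linear relation and projecting along a basis of $\overline K$ over $K$, we get a nontrivial recurrence with coefficients in $K[n,a_1^n,\dots,a_s^n]$, valid for $n>n_0$. Once multiplied by $n(n-1)\cdots(n-n_0)$, it holds for all $n\geq0$. This is an equation $\cL F=0$.
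\end{proof}

The \emph{$k$-kernel} of $f$ is the set of sequences $f(k^an+r)$ with $a\ge0$ and $0\le r<k^a$. The sequence is $k$-automatic if this set is finite, and $k$-regular in the sense of Allouche and Shallit \cite{AS} if it spans a finite-dimensional $K$-space. Let us call $f$ \emph{$(H,k)$-regular} if its kernel spans a finite-dimensional $H$-space, sequences being identified when they agree for large $n$. This holds for the coordinates of any solution of a system
\[
u(kn+r)=A_r(n)\,u(n)\qquad(0\le r<k),
\]
where the matrices $A_r$ have entries in $H$. By Proposition \ref{prop:kernel} below, such sequences are $(H,k)$-Mahler.

Thus a sequence that is regular over $H$ in two independent bases is $H$-recurrent. For $H=K$, this is Bell's extension of Cobham's theorem \cite{Bell}. Cobham's theorem follows in turn, because a linear recurrence sequence taking finitely many values is eventually periodic.

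\section{Sketch of the proofs}\label{sec:sketch}

We regard sequences as elements of a module over the ring $B$ of recurrence operators with coefficients in $H$. The $H$-recurrent sequences are the torsion elements. The ring $B$ is usually noncommutative, so we do not work with singularities of equations. We count dimensions over $H$ instead.

\medskip

\noindent{\bf Step 1.} A common solution $f$ lies in a module $\cM$ of finite rank that is stable under the Mahler operator of some base $\kappa$. It is also stable under the twists $f(n)\mapsto\eta^nf(n)$, where $\eta$ runs over the roots of unity of $q$-power order, for a prime $q\nmid\kappa$ (Sections \ref{sec:modules} and \ref{sec:base}). This is the only use of the second equation.

\medskip

\noindent{\bf Step 2.} The finitely generated submodules of $\cM$ of full rank form a metric space. The Mahler operator multiplies distances by $\kappa$, but it only permutes the twists. This forces the twists to have bounded orbits, and then a fixed point $N$ (Section \ref{sec:lattice}).

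\medskip

\noindent{\bf Step 3.} The module $N$ is spanned by eigenvectors of the twists. The support of an eigenvector converges $q$-adically, which is impossible if it is built from progressions of ratio a power of $\kappa$. Hence $N=0$ and $f$ is a torsion element (Section \ref{sec:proof1}).

\medskip

\noindent{\bf Step 4.} For Theorem \ref{thm:disjoint}, we solve a Mahler system by a matrix $U$ of Hahn series (Section \ref{sec:hahn}). We show that every linear relation among the entries of the matrix of K\"ahler differentials $dU\cdot U^{-1}$ passes to the entries of $xU'\cdot U^{-1}$, taken modulo rational functions (Section \ref{sec:fund}). This turns nonlinear equations in base $\ell$ into linear differential ones, to which Theorem \ref{thm:main} applies with $H=K(n)$ (Section \ref{sec:proof2}).

\section{Reformulation in terms of modules}\label{sec:modules}

In Sections \ref{sec:modules}--\ref{sec:proof1}, we fix a coefficient field $H$ over $K$, and all dimensions are taken over $H$. The substitutions $h(n)\mapsto h(an+b)$ are automorphisms of $H$.

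Let $\cS$ be the $H$-vector space of sequences $\Z\to K$, modulo those that vanish for large $n$. Let $B$ be the ring of skew Laurent polynomials $b=\sum h_jx^j$ with $h_j\in H$ and $xh(n)=h(n-1)x$. It acts on $\cS$ by
\[
(bf)(n)=\sum_jh_j(n)f(n-j).
\]
We use some standard facts about such rings (see \cite{GW}). By Euclidean division, $B$ is a left and right principal ideal domain, and $B/Bb$ is finite-dimensional for $b\ne0$. The torsion elements of a left $B$-module form a submodule. A finitely generated module is a torsion module if and only if it is finite-dimensional. The \emph{rank} of a module, which is the maximal number of $B$-linearly independent elements, is additive in exact sequences.

A submodule $N\subset\cS$ is \emph{saturated} if $\cS/N$ is torsion-free. The \emph{saturation} of $N$ is the inverse image of the torsion submodule of $\cS/N$, and it has the same rank as $N$. If $N\subset N'$ have the same finite rank and $N$ is saturated, then $N=N'$.

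For $m\ge1$, $r\in\Z$ and $\eta\in K^*$, we put
\[
(\sigma_mf)(n):=f(n/m),\qquad(\Lambda_{m,r}f)(n):=f(mn+r),\qquad(\rho_\eta f)(n):=\eta^nf(n).
\]
Thus $f$ is $(H,k)$-Mahler if and only if $\sum_ib_i\sigma_k^if=0$ for some $b_i\in B$, not all zero, and $f$ is $H$-recurrent if and only if it is a torsion element. For $b=\sum h_jx^j$, put $b^{(m)}:=\sum h_j(n/m)x^{mj}$. Evaluation at $n$ gives
\begin{gather}
f=\sum_{r=0}^{m-1}x^r\sigma_m\Lambda_{m,r}f,\qquad
\sigma_mb=b^{(m)}\sigma_m,\qquad \Lambda_{m,0}\,b^{(m)}=b\,\Lambda_{m,0},\label{eq:id1}\\
\rho_\eta x=\eta x\rho_\eta,\qquad
\rho_\eta\sigma_m=\sigma_m\rho_{\eta^m},\qquad
\Lambda_{m,r}\,\rho_\eta=\eta^r\rho_{\eta^m}\Lambda_{m,r}.\label{eq:id2}
\end{gather}
The map $\rho_\eta$ is $H$-linear. By \eqref{eq:id2}, it permutes the submodules of $\cS$ and preserves rank and finite generation.

For a submodule $N\subset\cS$, we define the submodule
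\[
N^{[m]}:=\{f\in\cS \mid \Lambda_{m,r}f\in N\text{ for all }r\in\Z\}
=\bigoplus_{r=0}^{m-1}x^r\sigma_mN=B\,\sigma_mN.
\]
It is finitely generated if $N$ is. By \eqref{eq:id2},
\begin{equation}\label{eq:twist}
\rho_\eta\bigl(N^{[m]}\bigr)=(\rho_{\eta^m}N)^{[m]}.
\end{equation}

\begin{lem}\label{lem:pull}
Let $N$ be a submodule of $\cS$ and let $m,m'\geq1$.
\begin{enumerate}
\item[(i)] The map $N\mapsto N^{[m]}$ is injective and commutes with finite sums and intersections. Moreover $(N^{[m]})^{[m']}=N^{[mm']}$.
\item[(ii)] If $N'\subset N$, then $\dim N^{[m]}/N'^{[m]}=m\dim N/N'$.
\item[(iii)] The modules $N$ and $N^{[m]}$ have the same rank.
\item[(iv)] If $N$ is saturated, so is $N^{[m]}$.
\item[(v)] Assume that $K$ contains $m$ distinct $m$-th roots of unity. Then $N$ is stable under all $\rho_\eta$ with $\eta^m=1$ if and only if $N=N_0^{[m]}$ for some submodule $N_0$.
\end{enumerate}
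\end{lem}

\begin{proof}
The map $f\mapsto(\Lambda_{m,r}f)_{0\le r<m}$ is an additive bijection from $\cS$ to $\cS^m$ that sends $N^{[m]}$ onto $N^m$. Each of its components is semilinear with respect to an automorphism of $H$. Together with the definition of $N^{[m]}$, this gives (i) and (ii).

(iii) Every element of $B$ can be written $\sum_{0\le r<m}x^rb_r^{(m)}$ with $b_r\in B$. Separating residue classes modulo $m$, we see that $\sigma_m$ sends an independent family $(f_i)$ to an independent family. If $(f_i)$ is maximal in $N$, then by \eqref{eq:id1} every element of $\sigma_mN$ is a torsion element modulo the span of the $\sigma_mf_i$. So $(\sigma_mf_i)$ is maximal in $N^{[m]}$.

(iv) Let $bf\in N^{[m]}$ with $b\ne0$. The classes of $1,x^m,x^{2m},\dots$ in $B/Bb$ are linearly dependent over $H$, so $c^{(m)}\in Bb$ for some nonzero $c\in B$. Then $c\,\Lambda_{m,0}f=\Lambda_{m,0}(c^{(m)}f)\in N$, whence $\Lambda_{m,0}f\in N$. The same argument applied to $x^{-r}f$ gives $\Lambda_{m,r}f\in N$.

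(v) A module $N_0^{[m]}$ is stable by \eqref{eq:twist}. Conversely, assume that $N$ is stable, and let $N_0$ be the submodule $\{g\mid\sigma_mg\in N\}$. Clearly $N_0^{[m]}\subset N$. For $f\in N$, we have
\[
\sigma_m\Lambda_{m,r}f=\frac1m\sum_{\eta^m=1}\rho_\eta(x^{-r}f)\in N,
\]
so $f\in N_0^{[m]}$.
\end{proof}

\begin{cor}\label{cor:stable}
Let $\cM\subset\cS$ be saturated and of finite rank. If $\sigma_m\cM\subset\cM$, or if $\cM\subset\cM^{[m]}$, then $\cM^{[m]}=\cM$.
\end{cor}

\begin{proof}
Both modules are saturated and have the same rank, and one contains the other.
\end{proof}

Note that if $\sigma_mN\subset N$, then by \eqref{eq:id1} the saturation of $N$ is also stable under $\sigma_m$.

\begin{prop}\label{prop:kernel}
For $f\in\cS$, the following are equivalent.
\begin{enumerate}
\item[(i)] The sequence $f$ is $(H,k)$-Mahler.
\item[(ii)] The sequences $\sigma_k^if$, $i\ge0$, generate a module of finite rank.
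\item[(iii)] The $k$-kernel of $f$ generates a module of finite rank.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that $\sum_{i\le d}b_i\sigma_k^if=0$ with $b_d\ne0$. Applying powers of $\sigma_k$ and arguing by induction, we see that every $\sigma_k^if$ lies in the saturation of $\sum_{i<d}B\sigma_k^if$. Thus (i) implies (ii). The converse is clear.

Assume (ii), and let $\cM$ be the saturation of the module in question. Then $\cM=\cM^{[k]}$ by Corollary \ref{cor:stable}, so $\cM$ contains the kernel of $f$.

Finally, assume (iii). The module $N$ generated by the kernel satisfies $N\subset N^{[k]}$. By Lemma \ref{lem:pull}(iv), its saturation $\cM$ satisfies $\cM\subset\cM^{[k]}$. Hence $\cM=\cM^{[k]}$, and $\cM$ contains every $\sigma_k^if$.
\end{proof}

\section{Reduction to a single base}\label{sec:base}

In this section we exchange the second equation for a stability property under twists. The change of base in the proof follows the section ``Conditions on $k$ and $\ell$'' of \cite{AB}. Twists of Mahler series by roots of unity also play a role in \cite{BS}.

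\begin{prop}\label{prop:base}
Let $K$ be algebraically closed, let $k$ and $\ell$ be multiplicatively independent, and let $f$ be both $(H,k)$- and $(H,\ell)$-Mahler. Then there are an integer $\kappa\ge2$, a prime $q$, and a submodule $\cM\subset\cS$ of finite rank containing $f$, with the following properties.
\begin{enumerate}
\item[(i)] The prime $q$ does not divide $\kappa$ and is not the characteristic of $K$.
\item[(ii)] One has $\cM^{[\kappa]}=\cM$.
\item[(iii)] The module $\cM$ is stable under $\rho_\eta$ for every root of unity $\eta$ of $q$-power order.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cM$ be the saturation of the module generated by all $\sigma_k^i\sigma_\ell^jf$ with $i,j\geq0$. The module $N:=\sum_iB\sigma_k^if$ has finite rank. Let $e$ be the order of an equation for $f$ in base $\ell$. Applying $\sigma_k^i\sigma_\ell^j$ to this equation and using induction on $j$, we see that $\cM$ is the saturation of $\sum_{j<e}N^{[\ell^j]}$. So $\cM$ has finite rank.

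Let $\Gamma$ be the set of integers $m\ge1$ with $\cM^{[m]}=\cM$. It contains $k$ and $\ell$ by Corollary \ref{cor:stable}. By Lemma \ref{lem:pull}(i), it is closed under products, and under quotients when these are integers.

Let $\nu_p$ be the $p$-adic valuation. Since $k$ and $\ell$ are independent, the ratios $\nu_p(k)/\nu_p(k\ell)$, for primes $p\mid k\ell$, are not all equal. Choose a prime at which the ratio is minimal and one at which it is maximal. At least one of them is not the characteristic of $K$. Call it $q$. After exchanging $k$ and $\ell$ if necessary, we may assume that the ratio is minimal at $q$. Then
\[
\kappa:=k^{\nu_q(k\ell)}(k\ell)^{-\nu_q(k)}
\]
is an integer greater than $1$ and prime to $q$, and it belongs to $\Gamma$. Finally, a root of unity $\eta$ of $q$-power order satisfies $\eta^m=1$ for some $m\in\Gamma$, so $\rho_\eta\cM=\cM$ by \eqref{eq:twist}.
\end{proof}

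\section{Existence of an invariant lattice}\label{sec:lattice}

Throughout this section, $K$ is algebraically closed and $\kappa$, $q$ and $\cM$ are as in Proposition \ref{prop:base}. We write $\mu_e$ for the group of $q^e$-th roots of unity and $\mu$ for the union of these groups. They act on $\cM$ through the twists. A \emph{lattice} is a finitely generated submodule of $\cM$ that has the same rank as $\cM$. We shall prove the following result.

\begin{prop}\label{prop:lattice}
There is a $\mu$-stable lattice $N$ such that $N^{[\kappa]}=N$.
\end{prop}

If $N$ and $N'$ are lattices, so are $N+N'$, $N\cap N'$, $N^{[\kappa]}$ and $\rho_\eta N$ for $\eta\in\mu$. The module $(N+N')/(N\cap N')$ is a finitely generated torsion module. We can thus define the integer
\[
\delta(N,N'):=\dim\frac{N+N'}{N\cap N'}=\dim\frac{N+N'}{N}+\dim\frac{N+N'}{N'}.
\]

\begin{lem}\label{lem:metric}
The function $\delta$ is a $\mu$-invariant distance on the set of lattices. It has the following properties.
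\begin{enumerate}
\item[(i)] $\delta(N^{[\kappa]},N'^{[\kappa]})=\kappa\,\delta(N,N')$.
\item[(ii)] If $N$ and $N'$ are $\mu_e$-stable, then $q^e$ divides $\delta(N,N')$.
\item[(iii)] $\delta(N_1+N_2,N)+\delta(N_1\cap N_2,N)\le\delta(N_1,N)+\delta(N_2,N)$.
\end{enumerate}
\end{lem}

\begin{proof}
The module $(N+N'')/N''$ lies in $(N+N'+N'')/N''$, which is an extension of a quotient of $(N+N')/N'$ by $(N'+N'')/N''$. This gives the triangle inequality. The other axioms and the invariance are clear.

Property (i) follows from Lemma \ref{lem:pull}(i) and (ii). For (ii), apply Lemma \ref{lem:pull}(v) to $N+N'$ and $N\cap N'$, and then Lemma \ref{lem:pull}(ii).

For (iii), we work modulo $N\cap N_1\cap N_2$, so that all spaces are finite-dimensional and $\delta(X,N)=2\dim(X+N)-\dim X-\dim N$. The inequality then follows from Grassmann's formula and the inclusion $(N_1\cap N_2)+N\subset(N_1+N)\cap(N_2+N)$.
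\end{proof}

\begin{lem}\label{lem:bounded}
For every lattice $N$ and every $\eta\in\mu$, one has
\[
\delta(N,\rho_\eta N)\le\frac{2\,\delta(N,N^{[\kappa]})}{\kappa-1}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:twist} and Lemma \ref{lem:metric},
\[
\kappa\,\delta(N,\rho_{\eta^\kappa}N)=\delta\bigl(N^{[\kappa]},\rho_\eta(N^{[\kappa]})\bigr)
\le\delta(N,\rho_\eta N)+2\,\delta(N,N^{[\kappa]}).
\]
Since $q\nmid\kappa$, the map $\eta\mapsto\eta^\kappa$ permutes the finite group $\mu_e$. Taking the maximum of both sides over $\mu_e$ gives the bound.
\end{proof}

We now pass from a bounded orbit to a fixed point. This step is a variant of a theorem of Schlichting \cite{Sc} and of Bergman and Lenstra \cite{BL} on uniformly commensurable subgroups. We give a direct argument.

\begin{proof}[Proof of Proposition \ref{prop:lattice}]
Fix a lattice $N^*$, and let $D$ be the bound that Lemma \ref{lem:bounded} gives for it. For $e\ge1$, consider the $\mu_e$-invariant function
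\[
\varphi_e(X):=\sum_{\eta\in\mu_e}\delta(X,\rho_\eta N^*)
\]
on the set of lattices. Its values are nonnegative integers, so it attains a minimum. By Lemma \ref{lem:metric}(iii), a sum of two minimizers is a minimizer. Summing the $\mu_e$-translates of a minimizer, we obtain a $\mu_e$-stable minimizer $N_e$. Then
\[
q^e\delta(N_e,N^*)=\varphi_e(N_e)\le\varphi_e(N^*)\le q^eD.
\]
Choose $e$ with $q^e>2D$. For $e'\ge e$, the integer $\delta(N_e,N_{e'})$ is at most $2D$ and is divisible by $q^e$, so it is zero. Hence $N:=N_e$ is $\mu$-stable.

By \eqref{eq:twist}, the lattice $N^{[\kappa]}$ is also $\mu$-stable. Thus $\delta(N,N^{[\kappa]})$ is divisible by every power of $q$, and $N^{[\kappa]}=N$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

It remains to show that the invariant lattice vanishes.

\begin{prop}\label{prop:zero}
Let $K$, $\kappa$, $q$ and $\mu$ be as in Section \ref{sec:lattice}. If $N\subset\cS$ is a finitely generated $\mu$-stable submodule with $N^{[\kappa]}=N$, then $N=0$.
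\end{prop}

\begin{proof}
We first show that $N$ is generated by a finite-dimensional $\mu$-stable subspace. Let $W$ be a finite-dimensional $H$-subspace that generates $N$. For real $t\ge0$, put $W_t:=\sum_{|j|\le t}x^jW$. These subspaces are finite-dimensional and exhaust $N$. Since $N=N^{[\kappa]}$, there is a constant $c$ such that $W_c$ contains $\sigma_\kappa W$ and all $\Lambda_{\kappa,r}W$ with $|r|<\kappa$. From $\Lambda_{\kappa,0}\,x^{\kappa i+r}=x^i\Lambda_{\kappa,-r}$, we get $\Lambda_{\kappa,0}W_t\subset W_{t/\kappa+c}$.

For $\eta\in\mu$, let $t(\eta)$ be the least integer $t\geq0$ with $\rho_\eta W\subset W_t$. As $\rho_{\eta^\kappa}=\Lambda_{\kappa,0}\,\rho_\eta\,\sigma_\kappa$, we have
\[
t(\eta^\kappa)\le\frac{t(\eta)+c}{\kappa}+c.
\]
Taking the maximum over $\mu_e$ shows that $t$ is bounded on $\mu$. Therefore $V:=\sum_{\eta\in\mu}\rho_\eta W$ is finite-dimensional.

\medskip

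The operators $\rho_\eta$ commute and are diagonalizable on $V$, with eigenvalues in $\mu$. Every homomorphism $\mu\to\mu$ has the form $\eta\mapsto\eta^\alpha$ for a unique $q$-adic integer $\alpha$. Put
\[
N_\alpha:=\{g\in N\mid\rho_\eta g=\eta^\alpha g\text{ for all }\eta\in\mu\},\qquad V_\alpha:=V\cap N_\alpha.
\]
Then $V$ is the direct sum of finitely many $V_\alpha$. By \eqref{eq:id2}, we have $xN_\alpha=N_{\alpha+1}$ and $\sigma_\kappa N_\alpha\subset N_{\kappa\alpha}$. Since $N=\sum_jx^jV$, it follows that $N$ is the direct sum of the spaces $N_\alpha=\sum_jx^jV_{\alpha-j}$. Thus each $N_\alpha$ is finite-dimensional, and the $\alpha$ with $N_\alpha\ne0$ lie in finitely many classes modulo $\Z$.

Assume that $N\ne0$ and choose $\alpha$ with $N_\alpha\ne0$. As $\sigma_\kappa$ is injective, all the spaces $N_{\kappa^i\alpha}$ are nonzero. So two of the numbers $\kappa^i\alpha$ are congruent modulo $\Z$. After replacing $\alpha$ by one of them, we have $(\kappa^a-1)\alpha=s$ for some $a\ge1$ and $s\in\Z$. In particular, $\alpha$ is rational. The map $x^{-s}\sigma_{\kappa^a}$ sends $N_\alpha$ into itself. It is injective and semilinear with respect to an automorphism of $H$, so it sends a basis to a basis.

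Let $g_1,\dots,g_d$ be sequences that represent a basis of $N_\alpha$. There are then $h_{i,j}\in H$ such that
\begin{equation}\label{eq:self}
g_i(n)=\sum_{j=1}^dh_{i,j}(n)\,g_j\Bigl(\frac{n+s}{\kappa^a}\Bigr)\qquad\text{for all large }n.
\end{equation}
Let $Z$ be the set of integers $n>\alpha$ at which some $g_i$ is nonzero. This set is infinite. If $n\in Z$ is large, then by \eqref{eq:self} the number $n':=(n+s)/\kappa^a$ is an integer at which some $g_j$ is nonzero. Moreover $n-\alpha=\kappa^a(n'-\alpha)$. Hence $n'\in Z$, $n'<n$, and $\nu_q(n'-\alpha)=\nu_q(n-\alpha)$. By descent, $\nu_q(n-\alpha)$ is bounded on $Z$.

On the other hand, let $\eta$ have order $q^e$. Then $(\eta^n-\eta^\alpha)g_i(n)=0$ for all $i$ and all large $n$. So $\nu_q(n-\alpha)\ge e$ for all large $n\in Z$. Since $e$ is arbitrary, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
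An $H$-recurrent sequence is $(H,m)$-Mahler for every $m$. Conversely, let $f$ be both $(H,k)$- and $(H,\ell)$-Mahler.

We may assume that $K$ is algebraically closed. Indeed, let $c_i\in\overline K$ be linearly independent over $K$, and let $h_i\in H$ be not all zero. One of the $h_i$ is invertible, so $\sum c_ih_i(n)$ is nonzero at all large points of each $\frac1N\Z$. Thus $H':=\overline K\otimes_KH$ embeds in $\mathcal G_{\overline K}$ and is a domain. Being algebraic over $H$, it is a field, and so it is a coefficient field over $\overline K$. A nontrivial recurrence for $f$ over $H'$ yields one over $H$ by projection along a basis of $\overline K$ over $K$.

Now let $\cM$ be given by Proposition \ref{prop:base}. By Propositions \ref{prop:lattice} and \ref{prop:zero}, the zero module is a lattice of $\cM$. Hence $\cM$ has rank zero, and $f$ is $H$-recurrent.
\end{proof}

The theorem extends to any number of bases.

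\begin{cor}
Let $k_1,\dots,k_r$ be pairwise multiplicatively independent, and let $f_i$ be $(H,k_i)$-Mahler. If $f_1+\dots+f_r$ is $H$-recurrent, then so is every $f_i$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:kernel} and Lemma \ref{lem:pull}(iii), the $(H,k)$-Mahler sequences form a submodule of $\cS$ that is stable under every $\sigma_m$. The same is true of the $H$-recurrent sequences. Let $\cL=\sum b_j\sigma_{k_r}^j$ be a nonzero operator with $\cL f_r=0$. By induction on $r$, the sequence $\cL f_i$ is $H$-recurrent for $i<r$. So $f_i$ is $(H,k_r)$-Mahler, and it is $H$-recurrent by Theorem \ref{thm:main}. The same then holds for $f_r$.
\end{proof}

\section{Mahler equations over the field of Hahn series}\label{sec:hahn}

In Sections \ref{sec:hahn} and \ref{sec:fund}, the field $K$ is algebraically closed of characteristic zero. We consider the fields
\[
\LL:=\bigcup_{N\ge1}K(x^{1/N})\ \subset\ \PP:=\bigcup_{N\ge1}K((x^{1/N}))\ \subset\ \HH,
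\]
where $\HH$ is the field of Hahn series $\sum_{\gamma\in\Q}c_\gamma x^\gamma$ with well-ordered support. They carry the derivation $\theta:=x\,d/dx$ and the automorphisms $\sigma_m\colon x\mapsto x^m$, which satisfy $\theta\sigma_m=m\sigma_m\theta$.

We fix $k\ge2$ and write $\sigma:=\sigma_k$. Let $\MM$ be the set of $y\in\HH$ such that the $\sigma^iy$, $i\geq0$, span a finite-dimensional $\LL$-space. It is an $\LL$-algebra that contains the $k$-Mahler power series and is stable under $\theta$ and every $\sigma_m^{\pm1}$.

\subsection{Reduction to constant systems}

The next two lemmas belong to the local theory of Mahler systems. Lemma \ref{lem:local}(ii) is due to Roques \cite{Ro}. We include proofs because we also need the intermediate statements.

\begin{lem}\label{lem:const}
The following properties hold.
\begin{enumerate}
\item[(i)] If $w\in\HH^n$ satisfies $\sigma w=Sw$ with $S\in\GL_n(K)$, then $w\in K^n$.
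\item[(ii)] For $\lambda\in K^*$, the map $\sigma-\lambda$ is bijective on $\HH/K$. If $c_-$ and $c_+$ are the parts of $c\in\HH$ with negative and positive exponents, the inverse image of $c$ is
\[
\sum_{i\ge1}\lambda^{i-1}\sigma^{-i}c_--\sum_{i\ge0}\lambda^{-i-1}\sigma^ic_+.
\]
\item[(iii)] Let $s$ be an automorphism of a finite-dimensional $K$-space $V$. Every $\HH$-subspace of $\HH\otimes_KV$ that is stable under $\sigma\otimes s$ is spanned by elements of $V$.
\end{enumerate}
\end{lem}

\begin{proof}
A well-ordered subset of $\Q$ that is stable under multiplication by $k$ and by $1/k$ is contained in $\{0\}$. This gives (i) and the injectivity in (ii). For every $\varepsilon>0$, only finitely many of the series $\sigma^{-i}c_-$ have an exponent below $-\varepsilon$, and the valuation of $\sigma^ic_+$ tends to infinity. So both sums in (ii) are Hahn series. They telescope when $\sigma-\lambda$ is applied.

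For (iii), taking the top exterior power reduces us to a stable line $\HH w$. Choose a complete flag $(V_j)$ of $V$ stable under $s$, and let $j$ be minimal with $w\in\HH\otimes V_j$. Scale $w$ so that its image in $\HH\otimes(V_j/V_{j-1})$ is constant. Then $(\sigma\otimes s)w=aw$, where $a\in K^*$ is the eigenvalue of $s$ on $V_j/V_{j-1}$. By (i), $w\in V$.
\end{proof}

\begin{lem}\label{lem:local}
The following properties hold.
\begin{enumerate}
\item[(i)] Let $V\ne0$ be a finite-dimensional $\PP$-space with an injective $\sigma$-semilinear endomorphism, also denoted by $\sigma$. Then $\sigma v=\lambda v$ for some $v\ne0$ and some $\lambda\in K^*$.
\item[(ii)] For every $A\in\GL_n(\PP)$, there are $U\in\GL_n(\HH)$ and $S\in\GL_n(K)$ such that $\sigma(U)=AUS^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $V$ has no stable subspace other than $0$ and $V$. Then $V$ has a basis $u,\sigma u,\dots,\sigma^{n-1}u$, and there is a relation $\sum_{i=0}^na_i\sigma^iu=0$ with $a_n\ne0$. Since $\sigma$ is bijective, $a_0\ne0$, and we may take $a_0=1$.

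Let $\nu$ be the maximum of $-\val(a_i)/(k^i-1)$ over the $i\ge1$ with $a_i\ne0$. For some $N$, the series $b_i:=a_ix^{(k^i-1)\nu}$ all lie in $K[[x^{1/N}]]$, and $b_i(0)\neq0$ for some $i\geq1$. Let $\lambda$ be a root of $1+\sum_{i\ge1}b_i(0)\lambda^i$. The map $z\mapsto-\sum_{i\ge1}b_i\lambda^i\sigma^i(z)$ is a contraction of $1+x^{1/N}K[[x^{1/N}]]$, so it has a fixed point $z$. Then $y:=x^\nu z$ satisfies $\sum_{i=0}^na_i\lambda^i\sigma^i(y)=0$.

The linear map $\psi\colon V\to\PP$ with $\psi(\sigma^iu)=\lambda^i\sigma^i(y)$ thus satisfies $\psi\circ\sigma=\lambda\sigma\circ\psi$. Its kernel is stable, so $\psi$ is bijective. We take $v:=\psi^{-1}(1)$.

(ii) We show by induction on $\dim V$ that, for $V$ as in (i), the space $\HH\otimes_\PP V$ has a basis in which $\sigma$ has a constant triangular matrix. Take $v$ and $\lambda$ as in (i), and take such a basis $(\bar e_j)$ for $V/\PP v$. We lift its elements in order. Any lift $e_j$ satisfies $\sigma e_j=\sum_{i\le j}s_{j,i}e_i+cv$ with $s_{j,i}\in K$ and $c\in\HH$. Replacing $e_j$ by $e_j+zv$ changes $c$ into $c+\lambda\sigma(z)-s_{j,j}z$, which can be made constant by Lemma \ref{lem:const}(ii).

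Now apply this to the space with a basis $e$, written as a column, such that $\sigma e=Ae$. If the new basis $e'$ satisfies $\sigma e'=Se'$ and $e=Ue'$, then $\sigma(U)S=AU$.
\end{proof}

\subsection{Absence of torsion}

For $E\in\{\LL,\PP,\HH\}$ and $\ell\ge2$, let $\cA_\ell(E)$ be the ring $E[\theta][\sigma_\ell^{\pm1}]$ of differential Mahler operators. It has the $E$-basis $\theta^i\sigma_\ell^j$ with $i\ge0$ and $j\in\Z$. As an iterated Ore extension, it is a left and right Noetherian domain \cite{GW}. So the torsion elements of any module over it form a submodule. Conjugation by $\sigma_m$ is an automorphism of $\cA_\ell(E)$. Therefore, in the modules below, the torsion submodule is also stable under every $\sigma_m^{\pm1}$.

The following proposition is where Theorem \ref{thm:main} is used. We combine it with B\'ezivin's theorem \cite{Be}: \emph{a $k$-Mahler power series that is D-finite is rational}. This result over $\mathbb C$ applies to $K$, because every countable subfield of $K$ embeds in $\mathbb C$.

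\begin{prop}\label{prop:tf}
Let $\ell$ be multiplicatively independent of $k$. Then $\MM/\LL$ is a torsion-free $\cA_\ell(\LL)$-module, and $\HH\otimes_\LL(\MM/\LL)$ is a torsion-free $\cA_\ell(\HH)$-module.
\end{prop}

\begin{proof}
Let $y\in\MM$ be sent into $\LL$ by a nonzero element of $\cA_\ell(\LL)$. We first show that $y\in\PP$.

Assume the contrary. The classes of the $\sigma^iy$ span a nonzero finite-dimensional $\PP$-subspace of $\HH/\PP$, which consists of $\cA_\ell(\PP)$-torsion elements. By Lemma \ref{lem:local}(i), there are $\xi\in\HH\setminus\PP$, $\lambda\in K^*$ and a nonzero $\cL\in\cA_\ell(\PP)$ such that $\sigma\xi-\lambda\xi\in\PP$ and $\cL\xi\in\PP$. By Lemma \ref{lem:const}(ii), we can modify $\xi$ by an element of $\PP$ so that its support lies in finitely many sequences $(\gamma/k^i)_{i\geq1}$ with $\gamma<0$. This support is infinite.

After multiplying $\cL$ on the left by a power of $x$, we can write
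\[
\cL=\sum_{\nu\in\frac1N\Z,\ \nu\ge0}x^\nu\sum_jp_{\nu,j}(\theta)\,\sigma_\ell^j,
\]
where $j$ runs over a finite set, $p_{\nu,j}\in K[\theta]$, and some $p_{0,j}$ is nonzero. The support of $\xi$ is bounded and accumulates only at $0$. So the terms with $\nu>0$ contribute only finitely many negative exponents to $\cL\xi$. Since $\cL\xi\in\PP$, the series
\begin{equation}\label{eq:lead}
\sum_jp_{0,j}(\theta)\,\sigma_\ell^j\xi
\end{equation}
has finite support.

Let $\mathcal C$ be the set of cosets $\gamma k^\Z$ that meet the support of $\xi$ in an infinite set. It is finite and nonempty. As $\ell$ has infinite order modulo $k^\Z$, there is $C\in\mathcal C$ such that $\ell^iC\notin\mathcal C$ for all $i\ge1$. Let $j$ be maximal with $p_{0,j}\ne0$. The term of index $j$ in \eqref{eq:lead} has infinitely many exponents in $\ell^jC$, while the other terms have finitely many. This contradiction shows that $y\in\PP$.

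\medskip

Replacing $y$ by $x^a\sigma_Ny$ for suitable integers $a$ and $N$, we may now assume that $y\in K[[x]]$ and that its two equations have polynomial coefficients and involve no negative power of $\sigma_\ell$. The coefficient sequence of $y$ is then $(K(n),k)$- and $(K(n),\ell)$-Mahler. By Theorem \ref{thm:main}, $y$ is D-finite, and by B\'ezivin's theorem it is rational. This proves the first assertion.

Let $M$ be a finitely generated submodule of $\MM/\LL$, and let $Q$ be the skew field of fractions of $\cA_\ell(\LL)$. Being torsion-free, $M$ embeds in some $Q^r$. Multiplying on the right by a common denominator, we embed $M$ in $\cA_\ell(\LL)^r$. Then $\HH\otimes_\LL M$ embeds in $\HH\otimes_\LL\cA_\ell(\LL)^r=\cA_\ell(\HH)^r$, which is torsion-free. This gives the second assertion.
\end{proof}

\section{Fundamental matrices and their logarithmic derivatives}\label{sec:fund}

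We call $U\in\GL_n(\HH)$ a \emph{fundamental matrix} if $\sigma(U)=AUS^{-1}$ for some $A\in\GL_n(\LL)$ and $S\in\GL_n(K)$. The entries of $U$ and of $U^{-1}$ then belong to $\MM$.

Let $\Omega$ be the $\HH$-space of K\"ahler differentials of $\HH$ over $\LL$. The operators $\theta$ and $\sigma_m$ act on it by
\[
\theta(a\,db)=\theta(a)\,db+a\,d(\theta b),\qquad\sigma_m(a\,db)=\sigma_m(a)\,d(\sigma_mb).
\]
With a fundamental matrix $U$ we associate the two matrices
\[
\omega_U:=dU\cdot U^{-1}\qquad\text{and}\qquad T_U:=\theta(U)\,U^{-1},
\]
which have entries in $\Omega$ and in $\MM$, respectively. Let $\Omega_{\MM}\subset\Omega$ be the $\HH$-span of the entries of all the $\omega_U$. The goal of this section is the following statement.

\begin{prop}\label{prop:Phi}
The space $\Omega_\MM$ is stable under $\theta$ and every $\sigma_m^{\pm1}$. There is an $\HH$-linear map
\[
\Phi\colon\Omega_\MM\longrightarrow\HH\otimes_\LL(\MM/\LL)
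\]
that sends $(\omega_U)_{i,j}$ to $1\otimes(T_U)_{i,j}$ for every fundamental matrix $U$. It satisfies $\Phi\theta=\theta\Phi$ and $\Phi\sigma_m=m\sigma_m\Phi$.
\end{prop}

Fix a fundamental matrix $U$. Let $E$ be a field with $\LL\subset E\subset\HH$ and $\sigma(E)\subset E$. Let $I_E\subset E[Y,1/\det Y]$ be the ideal of relations satisfied by $U$, and put $R_E:=E[U,1/\det U]$. We define
\[
G_E:=\{g\in\GL_n(K)\mid P(Ug)=0\text{ for all }P\in I_E\}.
\]
We write $P'(Y)[M]$ for the derivative of $P$ at $Y$ in the direction $M$. We write $P^\sigma$ and $P^\theta$ for the result of applying $\sigma$ and $\theta$ to the coefficients of $P$. The next lemma is a form of the torsor theorem of difference Galois theory \cite[Theorem 1.13]{vdPS}.

\begin{lem}\label{lem:torsor}
The set $G_E$ is an algebraic group, and it acts on $R_E$ by the $E$-automorphisms $U\mapsto Ug$. Moreover, the following properties hold.
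\begin{enumerate}
\item[(i)] The ideal $\HH\otimes_EI_E$ consists of the elements of $\HH[Y,1/\det Y]$ that vanish at $Ug$ for all $g\in G_E$. The substitution $Y=UZ$ gives an isomorphism $\HH\otimes_ER_E\simeq\HH\otimes_KK[G_E]$ that is compatible with right translations.
\item[(ii)] The space $\mathfrak t_E:=\{M\in M_n(\HH)\mid P'(U)[MU]=0\text{ for all }P\in I_E\}$ is equal to $U(\HH\otimes_K\Lie G_E)U^{-1}$.
\item[(iii)] A linear form $\varphi$ on $M_n(\HH)$ vanishes on $\mathfrak t_E$ if and only if $\varphi(\omega_U)$ lies in the $\HH$-span of $dE$.
\end{enumerate}
\end{lem}

\begin{proof}
A matrix $g$ lies in $G_E$ if and only if $P(Y)\mapsto P(Yg)$ maps $I_E$ into itself. So $G_E$ is a Zariski closed submonoid of $\GL_n(K)$, hence a group, and it acts on $R_E$.

Let $J\subset\HH\otimes_KK[\GL_n]$ be the image of $\HH\otimes_EI_E$ under the substitution $Y=UZ$. It is a radical ideal, because the characteristic is zero. If $P\in I_E$, then $P^\sigma(AYS^{-1})\in I_E$. For $Q(Z)=P(UZ)$, we have $Q^\sigma(SZS^{-1})=P^\sigma(AUZS^{-1})$. Hence $J$ is stable under $Q\mapsto Q^\sigma(SZS^{-1})$. Now $K[\GL_n]$ is a union of finite-dimensional subspaces stable under conjugation by $S$. By Lemma \ref{lem:const}(iii), $J$ is therefore spanned by $J\cap K[\GL_n]$. The latter is a radical ideal with zero set $G_E$, so it is the ideal of $G_E$. This proves (i). Taking tangent spaces at $Z=1$ gives (ii).

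In characteristic zero, every $E$-derivation $R_E\to\HH$ extends to $\HH$. So $\mathfrak t_E$ is the set of matrices $\partial(U)U^{-1}$, where $\partial$ runs over the $E$-derivations of $\HH$. These derivations correspond to the linear forms on $\Omega$ that vanish on $dE$, which proves (iii).
\end{proof}

Let $1,y_1,\dots,y_r$ be a basis of the $\LL$-space spanned by $1$ and the entries of $T_U$. We write
\begin{equation}\label{eq:T}
T_U=T_0+\sum_{s=1}^ry_sT_s,\qquad T_0,\dots,T_r\in M_n(\LL).
\end{equation}

\begin{lem}\label{lem:T}
One has $T_s\in\mathfrak t_\LL$ for $1\le s\le r$. Moreover, $R_\LL$ has a derivation $\theta_0$ that agrees with $\theta$ on $\LL$, satisfies $\theta_0(U)=T_0U$, and commutes with $G_\LL$.
\end{lem}

\begin{proof}
Let $P\in I_\LL$. Applying $\theta$ to the equalities $P(Ug)=0$, $g\in G_\LL$, we find that $P^\theta(Y)+P'(Y)[T_UY]$ vanishes at every $Ug$. By Lemma \ref{lem:torsor}(i), it belongs to $\HH\otimes_\LL I_\LL$. Its components along $1,y_1,\dots,y_r$ thus lie in $I_\LL$:
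\[
P^\theta(Y)+P'(Y)[T_0Y]\in I_\LL,\qquad P'(Y)[T_sY]\in I_\LL\quad(1\le s\le r).
\]
Evaluating the second relation at $U$ gives $T_s\in\mathfrak t_\LL$. The first one shows that the derivation $P\mapsto P^\theta+P'(Y)[T_0Y]$, which commutes with right translations, passes to $R_\LL$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Phi}]
A block diagonal matrix with fundamental blocks is fundamental. Hence every $\HH$-linear relation among entries of matrices $\omega_U$ can be written $\varphi(\omega_U)=0$, for a single $U$ and a linear form $\varphi=(\varphi_{i,j})$. By \eqref{eq:T},
\begin{equation}\label{eq:Phi}
\sum_{i,j}\varphi_{i,j}\otimes(T_U)_{i,j}=\sum_{s=1}^r\varphi(T_s)\otimes y_s\qquad\text{in }\HH\otimes_\LL(\MM/\LL).
\end{equation}
If $\varphi(\omega_U)=0$, the right-hand side vanishes by Lemmas \ref{lem:torsor}(iii) and \ref{lem:T}. So $\Phi$ is well defined.

The matrix $\sigma_m^{\pm1}(U)$ is fundamental. Its two associated matrices are $\sigma_m^{\pm1}(\omega_U)$ and $m^{\pm1}\sigma_m^{\pm1}(T_U)$. This gives the assertions about $\sigma_m$.

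For a matrix $M$, put $\widetilde M:=\begin{pmatrix}M&0\\ \theta M&M\end{pmatrix}$. This operation is multiplicative and commutes with $d$ and $\theta$. Since
\[
\sigma(\widetilde U)=\begin{pmatrix}A&0\\ k^{-1}\theta A&k^{-1}A\end{pmatrix}\widetilde U\begin{pmatrix}S^{-1}&0\\0&kS^{-1}\end{pmatrix},
\]
the matrix $\widetilde U$ is fundamental. Its associated matrices are $\widetilde{\omega_U}$ and $\widetilde{T_U}$. Hence $\theta(\omega_U)_{i,j}$ lies in $\Omega_\MM$ and has image $1\otimes\theta(T_U)_{i,j}$. The Leibniz rule gives the assertions about $\theta$.
\end{proof}

\section{Proof of Theorem \ref{thm:disjoint}}\label{sec:proof2}

The proof follows a principle of parametrized Galois theory \cite{HS}, which also underlies \cite{ADH,ADHW}: a nonlinear relation forces a linear one on some quotient of the Galois group. Here the map $\Phi$ supplies the linear relation.

\begin{proof}[Proof of Theorem \ref{thm:disjoint}]
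Elements of $K[[x]]$ that are linearly independent over $K(x)$ remain so over $\overline K(x)$. We may thus assume that $K$ is algebraically closed. Separating exponents modulo $1$ shows that such elements also remain independent over $\LL$. So it suffices to prove that $\MM$ is linearly disjoint over $\LL$ from some field $E$ containing $\LL$ and $\mathfrak F_k$.

For $\ell$ multiplicatively independent of $k$, let $\Omega_\ell$ be the $\cA_\ell(\HH)$-torsion submodule of $\Omega$. It is an $\HH$-subspace stable under $\theta$ and every $\sigma_m^{\pm1}$. We set
\[
\Omega':=\sum_\ell\Omega_\ell,\qquad E:=\{a\in\HH\mid da\in\Omega'\}.
\]
Then $E$ is a field that contains $\LL$ and is stable under $\sigma$. Suppose that $y$ satisfies an algebraic differential $\ell$-Mahler equation. Then the $\theta^i\sigma_\ell^jy$ are algebraically dependent over $\LL$, so their differentials are linearly dependent over $\HH$. This means that $dy\in\Omega_\ell$. Hence $\mathfrak F_k\subset E$.

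\medskip

We claim that $\Phi$ vanishes on $\Omega_\MM\cap\Omega'$. Let $w\in\Omega_\MM$ lie in $\Omega_{\ell_1}+\dots+\Omega_{\ell_t}$. Annihilating the summands one after the other, we find nonzero operators $\cL_i\in\cA_{\ell_i}(\HH)$ with $\cL_1\cdots\cL_tw=0$. By Proposition \ref{prop:Phi}, we get $\cL_1^*\cdots\cL_t^*\Phi(w)=0$, where $\cL_i^*\neq0$ is obtained from $\cL_i$ by replacing $\sigma_{\ell_i}$ with $\ell_i\sigma_{\ell_i}$. Proposition \ref{prop:tf} then gives $\Phi(w)=0$.

\medskip

Let $U$ be a fundamental matrix, with $T_U$ written as in \eqref{eq:T}. Put $G:=G_\LL$ and $R:=R_\LL$. We have $G_E\subset G$, and we shall prove equality.

Let $\varphi$ be a linear form that vanishes on $\mathfrak t_E$. By Lemma \ref{lem:torsor}(iii), $\varphi(\omega_U)\in\Omega'$, so $\Phi(\varphi(\omega_U))=0$. By \eqref{eq:Phi}, this means that $\varphi(T_s)=0$ for $s\ge1$. Therefore $T_s\in\mathfrak t_E$, that is,
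\[
U^{-1}T_sU\in\HH\otimes_K\Lie G_E\qquad(1\le s\le r).
\]
These are relations with coefficients in $\LL$ satisfied by $U$. So they are also satisfied by $Ug$ for all $g\in G$. Let $N:=\bigcap_{g\in G}gG_Eg^{-1}$, a closed normal subgroup of $G$. In characteristic zero, $\Lie N=\bigcap_gg(\Lie G_E)g^{-1}$. Thus
\begin{equation}\label{eq:core}
U^{-1}T_sU\in\HH\otimes_K\Lie N\qquad(1\le s\le r).
\end{equation}

Let $y=P(U)\in R$ be fixed by $N$, where $P\in\LL[Y,1/\det Y]$. The function $Z\mapsto P(UZ)$ is constant on $N$. By \eqref{eq:core}, it follows that $P'(U)[T_sU]=0$ for $s\geq1$. Hence
\[
\theta y=P^\theta(U)+P'(U)[T_UU]=P^\theta(U)+P'(U)[T_0U]=\theta_0y.
\]
Since $\theta_0$ commutes with $G$, it preserves the ring of invariants $R^N$. So $\theta^jy=\theta_0^jy$ for all $j$. But $\theta_0$ also preserves the finite-dimensional $\LL$-space of polynomials of degree at most a given bound in the entries of $U$ and $U^{-1}$. Thus $y$ is annihilated by a nonzero element of $\LL[\theta]$. As $y\in\MM$, Proposition \ref{prop:tf} shows that $y\in\LL$.

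We have proved that $R^N=\LL$. By Lemma \ref{lem:torsor}(i), $K[G]^N=K$. This is the coordinate ring of the affine group $G/N$, so $N=G$ and $G_E=G$. By Lemma \ref{lem:torsor}(i) again, $I_E=E\otimes_\LL I_\LL$. In other words, $R$ and $E$ are linearly disjoint over $\LL$.

\medskip

It remains to check that every finite subset of $\MM$ lies in such a ring $R$. The subset lies in a nonzero finite-dimensional $\sigma$-stable $\LL$-subspace of $\HH$. A basis $v$ of this subspace, written as a column, satisfies $\sigma v=Av$ with $A\in\GL_n(\LL)$. Take $U$ and $S$ as in Lemma \ref{lem:local}(ii). Then $\sigma(U^{-1}v)=SU^{-1}v$, so $U^{-1}v$ is constant by Lemma \ref{lem:const}(i). Hence $v$ has its entries in $R$. This proves the first assertion of the theorem.

Finally, let $F$ be an irrational $k$-Mahler series. Then $1$ and $F$ are linearly independent over $\mathfrak F_k$, so $F\notin\mathfrak F_k$. By the definition of $\mathfrak F_k$, the series $F^{(i)}(x^{\ell^j})$ are algebraically independent over $K(x)$. They are all $k$-Mahler, so by linear disjointness they remain algebraically independent over $\mathfrak F_k$.
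\end{proof}

\end{document}
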